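\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\PL}{\mathrm{PL}}
\newcommand{\PE}{\mathrm{PE}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\ft}{\mathrm{ft}}
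\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ann}{\mathrm{ann}}
\newcommand{\eps}{\varepsilon}

\title[Quantum cohomology of matroids]{Convex piecewise-exponential functions and the quantum cohomology of matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper constructs the genus-zero Gromov--Witten theory of an arbitrary loopless matroid. Ranganathan and Usatine attached virtual classes to every matroid and left open whether they form a Gromov--Witten theory when the matroid is not realizable. We prove that they do: they satisfy the Kontsevich--Manin axioms over the Chow ring of the matroid, and they are numerically supported on curves in its Bergman fan. We also construct a quantum $K$-ring, whose pairing deforms the Ehrhart functional of Chan, Clader, Klivans, and Ross. The proofs replace a missing vector bundle by a convex piecewise-exponential function and localize to torus-fixed trees of rational curves.
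\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to count rational curves on a variety that need not exist. Every loopless matroid $\M$ has a Chow ring $A^*(\M)$ and a $K$-ring $K(\M)$. When $\M$ is realizable over $\C$, these are the corresponding rings of a smooth projective variety, the wonderful variety $W$, and counts of rational curves on $W$ deform their products. When $\M$ is not realizable, both rings still behave as though they came from such a variety \cite{AHK,LLPP}, but there are no curves to count.

Ranganathan and Usatine \cite{RU} found a candidate for the missing counts. The variety $W$ is cut out of the permutohedral variety $X$ by a section of a vector bundle, and the $K$-class $Q_\M$ of that bundle makes sense for every matroid \cite{BEST}. Let $\pi$ and $\varphi$ be the universal curve and universal map over the space $\Mb_{0,m}(X,\beta)$ of stable maps, and set $R=R\pi_*\varphi^*Q_\M$. In the realizable case, the virtual class of curves in $W$ pushes forward to
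\begin{equation}\label{eq:RU}
c_{\mathrm{top}}(R)\cap[\Mb_{0,m}(X,\beta)]^{\vir}.
\end{equation}
It follows that the quantum cohomology of $W$ depends only on $\M$. The class \eqref{eq:RU} and its logarithmic variants are defined for all matroids, and \cite{RU} poses the problem of obtaining from them a well-defined Gromov--Witten theory in the nonrealizable case.

The difficulty is that the top Chern class is multiplicative on vector bundles but not on $K$-classes. In the realizable case, $R$ is a bundle that surjects onto $\ev_i^*Q_\M$, so
\begin{equation}\label{eq:factor}
c_{\mathrm{top}}(R)=c_{\mathrm{top}}(R-\ev_i^*Q_\M)\cdot \ev_i^*c_{\mathrm{top}}(Q_\M).
\end{equation}
Without this identity, it is not even clear that the invariants depend only on the images of their insertions in $A^*(\M)$.

Our language follows the work of Chan, Clader, Klivans, and Ross on Ehrhart fans \cite{CCKR}. They treat Euler characteristics without a complete variety by regarding $K$-classes as piecewise-exponential functions, and by counting lattice points through a recursion that removes one divisor at a time. We regard $Q_\M$ as such a function. Near each wall of the fan it is a sum of exponentials of \emph{convex} functions, so their Euler characteristics on that wall are honest lattice-point counts. A torus-fixed stable map of genus zero is a tree of covers of the curves associated to walls. Filtering this tree outward from a marking expresses $R-\ev_i^*Q_\M$ as a sum of such counts, with no negative terms. From this we deduce \eqref{eq:factor}, up to numerical equivalence, for every matroid, and we obtain the following solution to the problem. All of our rings have rational coefficients.

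\begin{introthm}[Theorems~\ref{thm:cohft} and \ref{thm:matroid}]\label{thm:A}
For every loopless matroid $\M$, the classes \eqref{eq:RU} define maps
\[
\Omega_{m,\beta}\colon A^*(\M)^{\otimes m}\to A^*(\Mb_{0,m})
\]
satisfying the genus-zero axioms of Kontsevich and Manin. In particular, $A^*(\M)$ has an associative big quantum product. If $\M$ is realizable over $\C$, this is the quantum product of its wonderful variety.
\end{introthm}

The same argument applies in $K$-theory, where it deforms the Ehrhart functional $\widetilde\chi_{\Sigma_\M}\colon K(\M)\to\Q$ of the Bergman fan $\Sigma_\M$.

\begin{introthm}[Theorems~\ref{thm:qk} and \ref{thm:matroid}]\label{thm:B}
For every loopless matroid $\M$, the $K$-theoretic analogues of \eqref{eq:RU} define a commutative Frobenius algebra over the Novikov ring. In curve degree zero, it is $K(\M)$ with the pairing $\widetilde\chi_{\Sigma_\M}(\xi\xi')$.
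\end{introthm}

In the logarithmic setting, Ranganathan and Usatine convert their class into a balanced weighted fan of tropical curves. If it is to count curves on $\M$, the curves that occur should lie in the Bergman fan, and we prove that they do.

\begin{introthm}[Theorem~\ref{thm:support} and Corollary~\ref{cor:tropical}]\label{thm:C}
The class $c_{\mathrm{top}}(R)$ is numerically trivial on the locus of stable maps that meet a torus orbit indexed by a cone outside $\Sigma_\M$. Consequently, every type of tropical curve with nonzero weight is contained in $|\Sigma_\M|$.
\end{introthm}

We know of no earlier proof of these statements for nonrealizable matroids. Existing extensions of Riemann--Roch to such matroids \cite{LLPP,Cheng,DGM} concern curve degree zero. We do not construct invariants in positive genus.

Several of our tools are borrowed. For a globally generated bundle, the deduction of an associative product from \eqref{eq:factor} goes back to Givental; see \cite{Pandharipande}. Coates and Givental \cite{CG} twist by arbitrary $K$-classes, but with an invertible characteristic class in place of $c_{\mathrm{top}}$. Localization is used in \cite{BEST} to show that $Q_\M$ itself has no Chern classes above its rank. Finally, our convexity condition is modeled on the nefness criterion for toric bundles \cite{HMP}. What we add is that this condition controls $R$ even when there is no bundle.

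\subsection*{Plan of the paper}
Section~\ref{sec:convex} defines convex piecewise-exponential functions and numerical bundles. Section~\ref{sec:trees} proves \eqref{eq:factor} for any convex function on a projective unimodular fan. Sections~\ref{sec:quantum} and \ref{sec:support} derive the quantum products and the support theorem in the same generality, and Section~\ref{sec:matroids} specializes to matroids.

\section{Convex piecewise-exponential functions}\label{sec:convex}

In this section, we introduce the functions that will stand in for vector bundles, along with the numerical property of bundles that we need them to share.

\subsection{Conventions}
We work over $\C$. Let $N$ be a lattice of rank $n\geq1$ with dual $M$, let $\Sigma$ be a projective unimodular fan in $N_\R$, and let $X$ be its toric variety, with torus $T$. We write $V(\sigma)$ for the orbit closure of a cone $\sigma$.

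Following \cite{CCKR}, let $\PL(\Sigma)$ be the group of integral piecewise-linear functions on $\Sigma$, and let $\PE(\Sigma)$ be the ring spanned by the functions $e^f$ with $f\in\PL(\Sigma)$. There is an isomorphism
\[
\PE(\Sigma)\cong K_T(X),\qquad e^f\mapsto \O\Big(\sum_\rho f(u_\rho)D_\rho\Big),
\]
which also holds for subfans and commutes with restriction \cite{BV,VV}. Here $u_\rho$ is the generator of the ray $\rho$ and $D_\rho=V(\rho)$. We use the same letter for a function and its $K$-class.

A \textbf{wall} is a cone $\tau$ of dimension $n-1$. It lies in two maximal cones $\sigma,\sigma'$, and $C_\tau=V(\tau)$ is a projective line. The star fan $\Sigma^\tau$ has two rays, with generators $\pm u$. A piecewise-linear function $f$ on $\sigma\cup\sigma'$ induces a function $g$ on $\Sigma^\tau$, well-defined up to a linear function, and
\[
a_\tau(f)=g(u)+g(-u)
\]
is the degree of $e^f$ on $C_\tau$. We call $f$ \textbf{convex along $\tau$} if $a_\tau(f)\geq0$.

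The Ehrhart polynomial of $\Sigma^\tau$ is $\chi([g])=1+g(u)+g(-u)$, and its recursion reads
\begin{equation}\label{eq:ehrhart}
\chi([g])=\chi([g-\delta])+1,
\end{equation}
where $\delta$ takes the value $1$ on one ray generator and $0$ on the other \cite[Section 3]{CCKR}. If $g$ is convex, then $\chi([g-\delta])$ counts the lattice points of a half-open segment. Equivalently, for the associated line bundle $L$ and a point $p$, it is the dimension of $H^0(L(-p))$, and $H^1(L(-p))=0$.

\subsection{Convexity}

\begin{definition}
A function $F\in\PE(\Sigma)$ has \textbf{rank $s$} if, on each maximal cone, it is a sum of $s$ exponentials of integral linear functions. It is \textbf{convex along $\tau$} if
\[
F=e^{f_1}+\dots+e^{f_s}\quad\text{on }\sigma\cup\sigma'
\]
for integral piecewise-linear functions $f_j$ on $\sigma\cup\sigma'$ that are convex along $\tau$. It is \textbf{convex} if it is convex along every wall.
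\end{definition}

The functions $f_j$ may vary with the wall, and no compatibility among them is required. Moreover, a particular decomposition of $F$ can conceal its convexity. For linear $\ell$ and $\ell'$, the relation $e^{\max(\ell,\ell')}+e^{\min(\ell,\ell')}=e^\ell+e^{\ell'}$ shows that the left side is convex, although $\min(\ell,\ell')$ is not.

\subsection{Numerical bundles}
Let $Y$ be a proper Deligne--Mumford stack. Write $K(Y)$ and $G(Y)$ for its Grothendieck groups of vector bundles and coherent sheaves. A polynomial $a$ in Chern classes is \textbf{numerically trivial} if $\deg(a\cap z)=0$ for all $z\in A_*(Y)$. A class $\xi\in K(Y)$ is numerically trivial if $\chi(Y,\xi\cdot\mathcal G)=0$ for all $\mathcal G\in G(Y)$. In both theories, we write $\equiv$ for equality modulo numerically trivial classes.

\begin{definition}
A class $V\in K(Y)$ of rank $\rho\geq0$ is a \textbf{numerical bundle} if $c_k(V)\equiv0$ and $\lambda^k(V^\vee)\equiv0$ for all $k>\rho$. Its Euler classes are
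\[
\eu(V)=c_\rho(V)\qquad\text{and}\qquad \eu^K(V)=\sum_{k=0}^\rho(-1)^k\lambda^k(V^\vee).
\]
\end{definition}

\begin{lemma}\label{lem:whitney}
Numerically trivial classes form an ideal and are preserved by pullback along morphisms of proper Deligne--Mumford stacks. If $V$ and $V'$ are numerical bundles, then so is $V+V'$, and
\[
\eu(V+V')\equiv\eu(V)\eu(V'),\qquad \eu^K(V+V')\equiv\eu^K(V)\eu^K(V').
\]
\end{lemma}

\begin{proof}
The first sentence follows from the definitions and the projection formula. For the second, expand $c_k(V+V')=\sum_{i+j=k}c_i(V)c_j(V')$ and discard the terms in which $i$ exceeds the rank of $V$ or $j$ exceeds the rank of $V'$. The same expansion holds for $\lambda^k$.
\end{proof}

\section{Localization on trees}\label{sec:trees}

We now prove the factorization on which the rest of the paper depends. Fix a convex $F\in\PE(\Sigma)$ of rank $s$, and let $\Mb=\Mb_{0,m}(X,\beta)$ with $m\geq1$. Denote the universal curve by $\pi\colon\mathcal C\to\Mb$, the universal map by $\varphi$, and the markings by $p_i$. Define equivariant $K$-classes
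\[
R=R\pi_*\varphi^*F\qquad\text{and}\qquad R_i=R\pi_*\big(\varphi^*F(-p_i)\big)=R-\ev_i^*F.
\]
By Riemann--Roch, their ranks are $s+c_1(F)\cdot\beta$ and $c_1(F)\cdot\beta$. They commute with base change. Also, $R$ is compatible with pullback along the map $\ft$ that forgets a marking, because stabilization contracts only rational curves on which $\varphi$ is constant.

\begin{theorem}\label{thm:key}
The classes $F$, $R_i$, and $R$ are numerical bundles. Moreover,
\[
\eu(R)\equiv\eu(R_i)\cdot\ev_i^*\eu(F)\qquad\text{and}\qquad \eu^K(R)\equiv\eu^K(R_i)\cdot\ev_i^*\eu^K(F).
\]
\end{theorem}

The proof uses two lemmas, which we state now and prove afterward. By the fixed locus of $\Mb$, we mean the reduced closed substack of stable maps that $T$ fixes up to isomorphism.

\begin{lemma}\label{lem:localize}
Let $Y$ be $X$ or $\Mb$, with fixed locus $Z$. If $V\in K_T(Y)$ has constant rank and $V|_Z$ is the class of an equivariant vector bundle, then $V$ is a numerical bundle.
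\end{lemma}

\begin{lemma}\label{lem:tree}
The restriction of $R_i$ to the fixed locus of $\Mb$ is the class of an equivariant vector bundle.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
At each fixed point of $X$, the class $F$ is a sum of $s$ characters. So $F$ is a numerical bundle by Lemma~\ref{lem:localize}, and $R_i$ is one by Lemmas~\ref{lem:localize} and \ref{lem:tree}. Now apply Lemma~\ref{lem:whitney} to $R=R_i+\ev_i^*F$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:localize}]
We use two standard facts. First, the forgetful maps $A_*^T(Y)\to A_*(Y)$ and $G_T(Y)\to G(Y)$ are surjective. Indeed, $Y$ is an open substack of a sum of line bundles over $[Y/T]$, so this follows from homotopy invariance and excision.

Second, the pushforwards $\iota_*\colon A^T_*(Z)\to A^T_*(Y)$ and $\iota_*\colon G_T(Z)\to G_T(Y)$ have torsion cokernels over $\mathrm{Sym}\,M_\Q$ and $\Z[M]$, respectively. For $X$, this is the localization theorem \cite{EG,Thomason}. For $\Mb$, write $\Mb\setminus Z=[U/\mathrm{GL}_k]$, where $U$ carries a commuting action of $T$, and let $T'\subseteq\mathrm{GL}_k$ be a maximal torus. The $T$-equivariant groups of $\Mb\setminus Z$ embed in the $(T\times T')$-equivariant groups of $U$. Finitely many stabilizers occur in $U$, and each projects to a proper subgroup of $T$. The same localization theorems then show that these groups are torsion over the coefficient ring of $T$, and excision gives the claim.

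Now let $k$ exceed the rank of $V$, and let $z\in A_*(Y)$. Choose an equivariant lift $\tilde z$, and a nonzero $h\in\mathrm{Sym}\,M_\Q$ such that $h\tilde z=\iota_*w$ for some $w$. Then
\[
h\int_Y c_k^T(V)\cap\tilde z=\int_Z c_k^T(V|_Z)\cap w=0,
\]
because $V|_Z$ is the class of a bundle of rank less than $k$. Since $\mathrm{Sym}\,M_\Q$ is a domain, the integral on the left vanishes. Setting the equivariant parameters to zero gives $\deg(c_k(V)\cap z)=0$. The proof for $\lambda^k(V^\vee)$ is identical, using the equivariant Euler characteristic and the domain $\Z[M]$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tree}]
We recall the description of the fixed locus from \cite{GP,Liu}. Over a connected component $Z_0$, the curve $\mathcal C$ is a union of \emph{pieces} of two kinds:
\begin{enumerate}
\item maximal connected subcurves contracted to a fixed point of $X$;
\item smooth components covering some $C_\tau$, branched only over its fixed points.
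\end{enumerate}
The pieces are flat over $Z_0$. They are joined by nodes in the pattern of a tree, which is locally constant on $Z_0$.

Root this tree at the piece containing $p_i$. Each piece $P$ then has an entry point $p_P$, namely $p_i$ for the root and the node joining $P$ to its parent otherwise. Let $\mathcal C_k$ be the union of the pieces at distance at most $k$ from the root, and let $\mathcal C_{-1}$ be the section $p_i$. These are $T$-invariant closed substacks of $\mathcal C$. The ideal of $\mathcal C_{k-1}$ in $\mathcal C_k$ is the direct sum of the sheaves $\O_P(-p_P)$ over the pieces at distance $k$. Thus, $\O_{\mathcal C}(-p_i)$ has an equivariant filtration with these quotients, and
\begin{equation}\label{eq:tree}
R_i|_{Z_0}=\sum_P R\pi_*\big(\varphi^*F|_P(-p_P)\big).
\end{equation}
Pieces that are permuted by monodromy are grouped together here, and they contribute a pushforward from a finite \'etale cover of $Z_0$. The filtration proves \eqref{eq:tree} when $F$ is a bundle, and both sides are additive in $F$.

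If $P$ is contracted, then $\varphi^*F|_P$ is pulled back from a point. Since $P$ is connected of arithmetic genus zero, $H^*(P,\O(-p_P))=0$, so $P$ contributes nothing.

If $P$ covers $C_\tau$ with degree $d$, then its contribution depends only on $F|_{C_\tau}$. By convexity, $F|_{C_\tau}$ is a sum of equivariant line bundles $L_j$ of degrees $a_\tau(f_j)\geq0$. On each fiber, $\varphi^*L_j(-p_P)$ has degree $d\,a_\tau(f_j)-1\geq-1$. It therefore has no $H^1$, and the dimension of its $H^0$ is the half-open lattice-point count in \eqref{eq:ehrhart} for the function $df_j$. By cohomology and base change, its derived pushforward is an equivariant vector bundle. Hence every term of \eqref{eq:tree} is the class of such a bundle.
\end{proof}

\begin{remark}\label{rem:walls}
For a function $F$ of rank $s$, this proof uses convexity only along those walls $\tau$ for which $C_\tau$ is covered by some fixed stable map of class $\beta$.
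\end{remark}

\section{Quantum products}\label{sec:quantum}

In this section, we use Theorem~\ref{thm:key} to construct Gromov--Witten theories. Set $\eps=\eu(F)$ and $\eps^K=\eu^K(F)$, and define
\[
H_F=A^*(X)/\ann(\eps)\qquad\text{and}\qquad K_F=K(X)_\Q/\ann(\eps^K).
\]
The pairings $\int_X\gamma\gamma'$ and $\chi(X,\xi\xi')$ are perfect. Hence $H_F$ and $K_F$ have perfect pairings
\[
(\gamma,\gamma')=\int_X\gamma\gamma'\eps\qquad\text{and}\qquad(\xi,\xi')=\chi(X,\xi\xi'\eps^K).
\]
The next lemma converts the diagonal of $X$ into the diagonal of either quotient.

\begin{lemma}\label{lem:diagonal}
Let $\{\phi_a\},\{\phi^a\}$ be dual bases of $A^*(X)$, and let $\{\psi_b\},\{\psi^b\}$ be dual bases of $H_F$. If $u$ and $v$ are linear maps on $A^*(X)$ and $u$ vanishes on $\ann(\eps)$, then
\[
\sum_a u(\phi_a)\otimes v(\phi^a)=\sum_b u(\psi_b)\otimes v(\eps\psi^b).
\]
The same holds for $K(X)_\Q$, $K_F$, and $\eps^K$.
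\end{lemma}

\begin{proof}
The left side is independent of the basis. Take $\{\phi_a\}$ to consist of lifts of the $\psi_b$ together with a basis of $\ann(\eps)$. The latter elements contribute zero, and the element dual to the lift of $\psi_b$ is $\eps\psi^b$.
\end{proof}

\subsection{Quantum cohomology}
For $m\geq3$, let $\st\colon\Mb\to\Mb_{0,m}$ be the stabilization map, and define
\[
\Omega_{m,\beta}(\gamma_1,\dots,\gamma_m)=\st_*\Big(\eu(R)\prod_{i=1}^m\ev_i^*\gamma_i\cap[\Mb]^{\vir}\Big).
\]

\begin{theorem}\label{thm:cohft}
The maps $\Omega_{m,\beta}$ descend to $H_F^{\otimes m}$. They are $S_m$-equivariant, vanish unless $\beta$ is effective, and satisfy the following axioms.
\begin{enumerate}
\item \emph{Grading.} For homogeneous insertions, $\Omega_{m,\beta}(\gamma_1,\dots,\gamma_m)$ has codimension
\[
\sum_i\deg\gamma_i-(n-s)-\big(c_1(X)-c_1(F)\big)\cdot\beta.
\]
\item \emph{Degree zero.} $\Omega_{m,0}(\gamma_1,\dots,\gamma_m)=(\gamma_1\cdots\gamma_m,1)\,[\Mb_{0,m}]$.
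\item \emph{Unit.} $\Omega_{m+1,\beta}(\gamma_1,\dots,\gamma_m,1)=\ft^*\Omega_{m,\beta}(\gamma_1,\dots,\gamma_m)$, and $\Omega_{3,\beta}(\gamma,\gamma',1)=0$ for $\beta\neq0$.
\item \emph{Divisor.} For $D\in A^1(X)$,
\[
\ft_*\Omega_{m+1,\beta}(\gamma_1,\dots,\gamma_m,D)=(D\cdot\beta)\,\Omega_{m,\beta}(\gamma_1,\dots,\gamma_m).
\]
In particular, $\Omega_{m,\beta}=0$ unless $\beta$ defines a linear functional on $H_F^1$.
\item \emph{Splitting.} Let $\{1,\dots,m\}=I\sqcup J$ with $|I|,|J|\geq2$, and let $\jmath\colon\Mb_{0,|I|+1}\times\Mb_{0,|J|+1}\to\Mb_{0,m}$ be the associated boundary divisor. Then
\[
\jmath^*\Omega_{m,\beta}(\gamma_1,\dots,\gamma_m)=\sum_{\beta'+\beta''=\beta}\sum_b\Omega_{|I|+1,\beta'}(\gamma_I,\psi_b)\otimes\Omega_{|J|+1,\beta''}(\psi^b,\gamma_J).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Numerical and rational equivalence agree on products of the spaces $\Mb_{0,m}$. We may therefore replace $\eu(R)$ by a numerically equivalent class before pushing forward to such a product. Let $\Omega^{(i)}$ be defined like $\Omega$, but with $\eu(R_i)$ in place of $\eu(R)$. Theorem~\ref{thm:key} gives
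\begin{equation}\label{eq:descent}
\Omega_{m,\beta}(\gamma_1,\dots,\gamma_m)=\Omega^{(i)}_{m,\beta}(\gamma_1,\dots,\eps\gamma_i,\dots,\gamma_m).
\end{equation}
This vanishes when $\gamma_i\in\ann(\eps)$, which proves descent.

Equivariance and effectivity are clear, and (1) is a dimension count. For (2), we have $\Mb=\Mb_{0,m}\times X$, and $R$ is the pullback of $F$. The unit and divisor axioms for $X$ come from the compatibility of virtual classes with forgetting a marking \cite{Behrend}. Since $\eu(R)$ is pulled back under the forgetful map, capping those compatibilities with $\eu(R)$ gives (3) and (4). For the last assertion of (4), take $D\in\ann(\eps)$, so that the left side vanishes by descent.

For (5), let $\Mb'=\Mb_{0,|I|+1}(X,\beta')$ and $\Mb''=\Mb_{0,|J|+1}(X,\beta'')$, and write $\bullet$ for the extra marking on each. Behrend's splitting formula \cite{Behrend} states that
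\[
\jmath^![\Mb]^{\vir}=\sum_{\beta'+\beta''=\beta}\mathrm{gl}_*\Delta^!\big([\Mb']^{\vir}\times[\Mb'']^{\vir}\big),
\]
where $\Delta$ is the diagonal of $X$ and $\mathrm{gl}$ is the gluing map from $\Mb'\times_X\Mb''$. Separating the two sides of the node gives
\[
\mathrm{gl}^*R=R'+R''_\bullet,
\]
where primes indicate the factor on which a class is defined. Both summands are numerical bundles by Theorem~\ref{thm:key}, so $\mathrm{gl}^*\eu(R)\equiv\eu(R')\eu(R''_\bullet)$ by Lemma~\ref{lem:whitney}. Since $[\Delta]=\sum_a\phi_a\otimes\phi^a$, the left side of (5) equals
\[
\sum_{\beta'+\beta''=\beta}\sum_a\Omega_{|I|+1,\beta'}(\gamma_I,\phi_a)\otimes\Omega^{(\bullet)}_{|J|+1,\beta''}(\phi^a,\gamma_J).
\]
The first factor vanishes on $\ann(\eps)$, so Lemma~\ref{lem:diagonal} replaces $\phi_a$ and $\phi^a$ by $\psi_b$ and $\eps\psi^b$. Applying \eqref{eq:descent} to the second factor finishes the proof.
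\end{proof}

Let $\Lambda$ be the Novikov ring, consisting of formal rational combinations of symbols $q^\beta$ with $\beta$ effective. The axioms above imply that, for a formal parameter $t\in H_F$, the rule
\[
(\gamma\star_t\gamma',\gamma'')=\sum_{\beta,k}\frac{q^\beta}{k!}\int_{\Mb_{0,k+3}}\Omega_{k+3,\beta}(\gamma,\gamma',\gamma'',t,\dots,t)
\]
defines a commutative, associative, unital product \cite[Section 4]{KM}. This is the \textbf{big quantum product}.

\subsection{Quantum $K$-theory}
Let $\O^{\vir}$ be Lee's virtual structure sheaf \cite{Lee}. Define
\[
\langle\xi_1,\dots,\xi_m\rangle_\beta=\chi\Big(\Mb,\ \O^{\vir}\cdot\eu^K(R)\prod_{i=1}^m\ev_i^*\xi_i\Big).
\]
As in \eqref{eq:descent}, Theorem~\ref{thm:key} shows that these invariants descend to $K_F$. On $K_F\otimes\Lambda$, set
\[
g(\xi,\xi')=(\xi,\xi')+\sum_{\beta\neq0}q^\beta\langle\xi,\xi'\rangle_\beta,\qquad
g(\xi\star\xi',\xi'')=\sum_\beta q^\beta\langle\xi,\xi',\xi''\rangle_\beta.
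\]
The pairing $g$ is perfect because its constant term is, so the second formula defines $\star$.

\begin{theorem}\label{thm:qk}
The product $\star$ and the pairing $g$ make $K_F\otimes\Lambda$ a commutative Frobenius algebra with unit $1$. In curve degree zero, it is $K_F$ with the pairing $(\ ,\ )$.
\end{theorem}

\begin{proof}
Commutativity and the Frobenius property follow from the symmetry of the three-point invariants. We have $\langle\xi,\xi',\xi''\rangle_0=(\xi\xi',\xi'')$. For $\beta\neq0$, we have $\langle1,\xi,\xi'\rangle_\beta=\langle\xi,\xi'\rangle_\beta$, because $\ft_*\O^{\vir}=\O^{\vir}$ and $R$ is pulled back under $\ft$. This proves everything except associativity.

For associativity, we use the splitting formula of Givental and Lee \cite{Givental,Lee}. Let $y\in\Mb_{0,4}$ be the point separating $\{1,2\}$ from $\{3,4\}$. On $\Mb_{0,4}(X,\beta)$, the formula states that
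\[
\st^*[\O_y]\cdot\O^{\vir}=\sum_{k\geq0}(-1)^k\sum_{\beta_0+\dots+\beta_{k+1}=\beta}\mathrm{gl}_*\Delta^!\big(\O^{\vir}\boxtimes\dots\boxtimes\O^{\vir}\big).
\]
The terms are indexed by chains of $k+2$ stable maps, glued by imposing the diagonal at each node. The two ends have three markings each, and the $k$ middle maps have two markings each and nonzero degree.

Orient such a chain away from the end containing $1$ and $2$. Then $\mathrm{gl}^*R$ is the sum of the class $R$ on the first factor and the classes $R_\bullet$ on the later factors, where $\bullet$ is the incoming marking. By Theorem~\ref{thm:key} and Lemma~\ref{lem:whitney}, $\mathrm{gl}^*\eu^K(R)$ is numerically the product of their Euler classes.

Expand each diagonal in dual bases of $K(X)_\Q$, and apply Lemma~\ref{lem:diagonal} at the nodes in order. At each node, the preceding factor is an invariant $\langle\cdots\rangle$ and so vanishes on $\ann(\eps^K)$. The lemma inserts $\eps^K$ at the incoming marking of the next factor, which turns that factor into an invariant $\langle\cdots\rangle$ as well. With $\{\psi_b\},\{\psi^b\}$ now denoting dual bases of $K_F$, the chain contributes
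\[
(-1)^k\sum_{b_0,\dots,b_k}\langle\xi_1,\xi_2,\psi_{b_0}\rangle_{\beta_0}\langle\psi^{b_0},\psi_{b_1}\rangle_{\beta_1}\cdots\langle\psi^{b_k},\xi_3,\xi_4\rangle_{\beta_{k+1}}.
\]
The sum over the middle factors is the geometric series for the inverse of $g$. Therefore
\[
\sum_\beta q^\beta\chi\Big(\st^*[\O_y]\cdot\O^{\vir}\cdot\eu^K(R)\prod_{i=1}^4\ev_i^*\xi_i\Big)=g\big((\xi_1\star\xi_2)\star\xi_3,\ \xi_4\big).
\]
All points of $\Mb_{0,4}\cong\mathbb P^1$ have the same $K$-class, so the left side is symmetric in $\xi_1,\dots,\xi_4$. Exchanging $\xi_1$ and $\xi_3$ proves associativity.
\end{proof}

\section{The support of the virtual class}\label{sec:support}

Although $F$ has no section whose zero locus could contain our curves, we show in this section that $\eu(R)$ behaves as if it did. Let $B_F\subseteq X$ be the union of the orbit closures $V(\sigma)$ on which $\eps$ restricts to zero.

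\begin{theorem}\label{thm:support}
Let $Y$ be a proper Deligne--Mumford stack with a morphism to $\Mb$. If every stable map parametrized by $Y$ meets $B_F$, then the pullback of $\eu(R)$ to $Y$ is numerically trivial.
\end{theorem}

\begin{proof}
The universal curve over $\Mb$ is $\Mb_{0,m+1}(X,\beta)$, and the universal map is $\ev_{m+1}$. For each $V(\sigma)\subseteq B_F$, let
\[
Y_\sigma=Y\times_{\Mb}\ev_{m+1}^{-1}\big(V(\sigma)\big).
\]
On $Y_\sigma$, Theorem~\ref{thm:key} and Lemma~\ref{lem:whitney} give $\eu(R)\equiv\eu(R_{m+1})\cdot\ev_{m+1}^*\eps$. This is zero, because $\ev_{m+1}$ factors through $V(\sigma)$.

By hypothesis, the proper map $\bigsqcup_\sigma Y_\sigma\to Y$ is surjective, so it is surjective on rational Chow groups. The projection formula now shows that $\eu(R)$ has degree zero on every cycle of $Y$.
\end{proof}

\section{Matroids have Gromov--Witten theories}\label{sec:matroids}

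It remains to associate a convex function to a matroid and to identify the rings that it produces.

\subsection{The function of a matroid}
Let $\M$ be a loopless matroid of rank $r$ on $E=\{0,\dots,n\}$. Let $\Sigma$ be the braid fan in $N_\R=\R^E/\R(1,\dots,1)$, so that $X$ is the permutohedral variety. The Bergman fan $\Sigma_\M$ is the subfan whose cones are spanned by the indicator vectors of chains of flats. The rings $A^*(\M)$ and $K(\M)$ are those of the corresponding open toric subvariety of $X$.

A maximal cone $\sigma$ orders $E$ by decreasing coordinates. Let $B_\sigma$ be the greedy basis, consisting of the elements not spanned by their predecessors, and set
\[
F_\M|_\sigma=\sum_{k\notin B_\sigma}e^{x_0-x_k}.
\]

\begin{lemma}\label{lem:matroid}
These formulas define a convex function $F_\M\in\PE(\Sigma)$ of rank $s=n+1-r$. It is a sum of $s$ exponentials of elements of $\PL(\Sigma)$.
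\end{lemma}

\begin{proof}
Suppose that $\sigma$ and $\sigma'$ differ by swapping consecutive elements $i$ and $j$, with $i$ first in $\sigma$. The bases $B_\sigma$ and $B_{\sigma'}$ agree outside $\{i,j\}$ and have the same size. If they are equal, then $F_\M$ is a sum of exponentials of linear functions on $\sigma\cup\sigma'$.

Otherwise, each contains exactly one of $i$ and $j$. If $i\notin B_\sigma$, then $i$ is spanned by the elements before the pair, so $i\notin B_{\sigma'}$ and the bases would agree. Thus $i\in B_\sigma$ and $j\in B_{\sigma'}$, and on $\sigma\cup\sigma'$ we have
\[
F_\M=e^{x_0-\min(x_i,x_j)}+\sum_{k\notin B_\sigma\cup B_{\sigma'}}e^{x_0-x_k}.
\]
Every exponent here is convex.

In both cases, the multiset of exponents is continuous across the wall. Its $j$th largest member is therefore a continuous function $g_j$, and $g_j$ is linear on each maximal cone. Hence $F_\M=\sum_je^{g_j}$ lies in $\PE(\Sigma)$.
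\end{proof}

The nonequivariant class of $F_\M$ is the tautological quotient class $Q_\M$ of \cite{BEST}. We use the following known facts.
\begin{enumerate}
\item[(a)] The class $\eps=c_s(Q_\M)$ is the Bergman class. That is, for a cone $\sigma$ of dimension $r-1$, the degree of $\eps$ on $V(\sigma)$ is $1$ if $\sigma\in\Sigma_\M$ and $0$ otherwise \cite[Theorem 7.6]{BEST}.
\item[(b)] The pairing $\deg_\M(\gamma\gamma')$ on $A^*(\M)$ is perfect \cite{AHK}.
\item[(c)] For $\xi\in K(X)$, the number $\chi(X,\xi\eps^K)$ is the matroid Euler characteristic of the image of $\xi$ in $K(\M)$; see \cite{LLPP} and \cite[Section 4]{BKR}. This Euler characteristic is the Ehrhart functional $\widetilde\chi_{\Sigma_\M}$ \cite[Theorem B]{CCKR}.
\item[(d)] If $\M$ is realizable over $\C$, then $Q_\M$ is the class of a globally generated bundle with a regular section whose zero locus is $W$ \cite[Theorem 7.10]{BEST}. Restriction identifies $A^*(\M)$ with the cohomology of $W$ \cite{FY}.
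\end{enumerate}

\subsection{Proofs of the main theorems}

\begin{theorem}\label{thm:matroid}
For $F=F_\M$, restriction induces isomorphisms
\[
H_F\cong A^*(\M)\qquad\text{and}\qquad K_F\cong K(\M).
\]
They carry the pairings of Section~\ref{sec:quantum} to $\deg_\M(\gamma\gamma')$ and $\widetilde\chi_{\Sigma_\M}(\xi\xi')$. If $\M$ is realizable over $\C$, then the $\Omega_{m,\beta}$ are the Gromov--Witten classes of $W$.
\end{theorem}

\begin{proof}
Both restriction maps are surjective, being restrictions from a smooth variety to an open subvariety. By (a), the integral $\int_X\gamma\eps$ is the degree of the image of $\gamma$ in $A^*(\M)$. Combining (b) with Poincar\'e duality on $X$, we find that this image vanishes if and only if $\gamma\eps=0$. This gives the first isomorphism.

By Lemma~\ref{lem:matroid}, $F$ is a sum of line bundles $L_j$. Hence $\mathrm{ch}(\eps^K)=\prod_j(1-e^{-c_1(L_j)})$ is the product of $\eps$ and a unit. The Chern character is an isomorphism on smooth varieties and commutes with restriction, so the second isomorphism follows from the first. Fact (c) identifies the pairing.

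In the realizable case, (d) and the theorem of Kim, Kresch, and Pantev \cite{KKP} show that \eqref{eq:RU} is the pushforward of the sum of the virtual classes of $\Mb_{0,m}(W,\beta')$, over all $\beta'$ mapping to $\beta$. This is the comparison of \cite{RU}. There is at most one such $\beta'$, since $H^2(X)\to H^2(W)$ is surjective.
\end{proof}

Theorems~\ref{thm:A} and \ref{thm:B} now follow from Theorems~\ref{thm:cohft}, \ref{thm:qk}, and \ref{thm:matroid}.

For Theorem~\ref{thm:C}, consider a moduli space of genus-zero stable logarithmic maps to $X$, relative to its full toric boundary, with fixed contact orders at $m\geq1$ markings \cite{GS}. It is proper, and forgetting logarithmic structures maps it to $\Mb$. Its strata are indexed by combinatorial types of tropical maps to $\Sigma$. The weights of the tropical virtual class are the degrees of $\eu(R)$ on the closed strata of the appropriate dimension, possibly after a logarithmic modification.

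\begin{corollary}\label{cor:tropical}
If $\sigma\notin\Sigma_\M$, then $V(\sigma)\subseteq B_{F_\M}$. If the tropical curves of a given type are not contained in $|\Sigma_\M|$, then $\eu(R)$ is numerically trivial on the closure of the corresponding stratum, and on every proper Deligne--Mumford stack mapping to that closure.
\end{corollary}

\begin{proof}
If $\sigma\notin\Sigma_\M$, then no cone containing $\sigma$ belongs to $\Sigma_\M$. By (a), $\eps$ has degree zero on every $s$-dimensional orbit closure in $V(\sigma)$. These generate $A_s(V(\sigma))$, and $V(\sigma)$ is a smooth projective toric variety, so $\eps|_{V(\sigma)}=0$.

If a tropical curve is not contained in $|\Sigma_\M|$, then its type assigns a cone $\sigma\notin\Sigma_\M$ to some vertex, edge, or leg. The corresponding component, node, or marking maps into $V(\sigma)$. Meeting $V(\sigma)$ is a closed condition on stable maps, so Theorem~\ref{thm:support} applies.
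\end{proof}

\subsection{Independence of the ground set}
Adding a parallel element to $\M$ changes $X$ but not the lattice of flats. The next result shows that it does not change the Gromov--Witten classes either.

\begin{proposition}
The classes $\Omega_{m,\beta}$ depend only on the lattice of flats of $\M$.
\end{proposition}

\begin{proof}
It suffices to compare $\M$ with $\M'=\M\setminus i$, where $i\neq0$ is parallel to another element $j$. Set $h=x_0-\min(x_i,x_j)$. The line bundle $e^h$ is the pullback of $\O(1)$ along the toric morphism $X\to\mathbb P^1$ given by $x_i-x_j$. The fiber over $1$ is the permutohedral variety $X'$ of $E\setminus i$.

The later of $i$ and $j$ never belongs to $B_\sigma$. Hence $F'=F_\M-e^h$ has rank $s-1$, and it restricts to $F_{\M'}$ on $X'$. By the formulas in Lemma~\ref{lem:matroid}, $F'$ is convex along every wall with $a_\tau(h)=0$.

The function $h$ is linear on $|\Sigma_\M|$. So if $c_1(e^h)\cdot\beta\neq0$, then $\Omega_{m,\beta}=0$ by Theorem~\ref{thm:cohft}(4), and $\beta$ is not the class of a curve in $X'$.

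If $c_1(e^h)\cdot\beta=0$, then, since $e^h$ is nef, fixed stable maps of class $\beta$ cover only curves $C_\tau$ with $a_\tau(h)=0$. By Remark~\ref{rem:walls}, Theorem~\ref{thm:key} applies to $F'$, and
\[
\eu(R)\equiv\eu(R\pi_*\varphi^*e^h)\cdot\eu(R\pi_*\varphi^*F').
\]
By \cite{KKP}, the first factor cuts the virtual class of $X$ down to that of $X'$. The second factor restricts to the Euler class for $\M'$. The two theories therefore agree under the restriction isomorphism $A^*(\M)\cong A^*(\M')$.
\end{proof}

We close by checking that the quantum product can be a nontrivial deformation for a nonrealizable matroid.

\begin{example}
Let $\M$ be simple of rank at least three, and suppose that $\{i,j\}$ is a flat. For instance, take any pair in the V\'amos matroid, which is not realizable over any field. Let $D\subseteq X$ be the divisor of this flat and $x\in A^1(\M)$ its class.

The fan $\Sigma$ is a stellar subdivision of the nested fan of the building set of all nonempty subsets except $\{i,j\}$. So $D$ is the exceptional divisor of a blowup along a smooth center of codimension two. Let $\beta$ be the class of a fiber. Then $D\cdot\beta=-1$, and $\Mb_{0,1}(X,\beta)=D$ is unobstructed.

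The class $\beta$ is represented by $C_\tau$ for a wall that swaps $i$ and $j$ in the first two positions. Both elements are then in the greedy basis, so $c_1(F_\M)\cdot\beta=0$. Thus $R_3$ has rank zero on $\Mb_{0,3}(X,\beta)$, and Theorem~\ref{thm:key} gives $\eu(R)\equiv\ev_3^*\eps$. By the divisor equation on $X$,
\[
\Omega_{3,\beta}(x,x,\gamma)=(D\cdot\beta)^2\int_D\gamma\eps=\deg_\M(x\gamma).
\]
The coefficient of $q^\beta$ in $x\star_0x$ is therefore $x$, which is nonzero.
\end{example}

\end{document}
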